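\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathcal X}
\newcommand{\hh}{\mathfrak h}
\newcommand{\KK}{\mathfrak K}
\newcommand{\hA}{\hat A}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\scp}[2]{\langle #1,#2\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{Maxwell--Schr\"odinger dynamics and Bogoliubov theory for the Pauli--Fierz model up to the sharp ultraviolet exponent}
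\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N$ bosons of charge $N^{-1/2}$ that are minimally coupled to the quantized electromagnetic field, with an ultraviolet cutoff $\Lambda=N^\gamma$. For $0<\gamma<2$ we prove that the wave function is approximated in norm, at all times, by a solution of the Maxwell--Schr\"odinger equations for point charges together with a cutoff-free Bogoliubov evolution. This range includes cutoff lengths far below the classical electron radius, where the photon cloud of each particle has diverging kinetic energy. For $\gamma>2$ we prove that the norm approximation fails.
\end{abstract}

\section{Introduction}

The object of this paper is a system of $N$ bosons of charge $\lambda=N^{-1/2}$ in non-relativistic quantum electrodynamics. Its states are vectors in
\[
\mathcal H_N=L^2_s(\R^{3N})\otimes\F(\hh),\qquad \hh=\{f\in L^2(\R^3;\mathbb C^3):\ k\cdot f(k)=0\},
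\]
where $\F$ denotes the bosonic Fock space. They evolve with the Pauli--Fierz Hamiltonian
\begin{equation}\label{eq:H}
H_N=\sum_{j=1}^N\big(-i\nabla_j-\lambda\hA(x_j)\big)^2+\lambda^2\sum_{i<j}v(x_i-x_j)+H_f .
\end{equation}
Here $v(x)=(4\pi|x|)^{-1}$, $H_f=\dG(|k|)$, and $\hA=\hA^++\hA^-$ with $\hA^+=(\hA^-)^*$ and
\[
\hA^-_i(x)=a\big(1_{|k|\le\Lambda}G^i_x\big),\qquad
G_x^i(k)=\frac{e^{-ikx}}{(2\pi)^{3/2}\sqrt{2|k|}}\Big(e_i-\frac{k_ik}{|k|^2}\Big).
\]
We define $H_N$ by its quadratic form. Since $\norm{\hA(x)\Psi}\le C\Lambda\norm{(H_f+1)^{1/2}\Psi}$, the forms of $H_N+1$ and $H^0_N+1$, with $H_N^0=-\sum_j\Delta_j+H_f$, are comparable up to powers of $N$ and $\Lambda$.

Let $W(f)=e^{a^*(f)-a(f)}$. For large $N$ and $\Lambda$ one expects the state to stay close to $\psi_t^{\otimes N}\otimes W(\sqrt N\alpha_t)\Omega$, where
\begin{equation}\label{eq:MS}
i\partial_t\psi_t=h_t\psi_t,\qquad i\partial_t\alpha_t=|k|\alpha_t-\int G_x\cdot J_t(x)\,dx .
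\end{equation}
The notation is
\begin{gather*}
h_t=D_t^2+V_t,\qquad D_t=-i\nabla-A_t,\qquad A_t(x)=2\,\mathrm{Re}\scp{G_x}{\alpha_t},\\
\rho_t=|\psi_t|^2,\qquad V_t=v*\rho_t,\qquad J_t=2\,\mathrm{Re}\,\overline{\psi_t}D_t\psi_t .
\end{gather*}
The second equation says that $\Box A_t$ is the transverse part of $J_t$. Thus \eqref{eq:MS} is the Maxwell--Schr\"odinger system in the Coulomb gauge, without any regularization.

The obstacle to removing the cutoff is the term $\lambda^2\hA^2$, which surrounds every particle with a cloud of photon pairs. Three scales appear.
\begin{itemize}
\item To lowest order the cloud carries a kinetic energy $\Lambda^2/N^2$ per particle. This diverges for $\Lambda\gg N$, when the cutoff length is below the classical electron radius $\lambda^2$.
\item For $\Lambda\gg N^{3/2}$ the Lieb--Loss upper bound $CN^{3/7}\Lambda^{12/7}$ on the ground state energy (proved without the Coulomb term \cite{LL}) is far below the energy of a product state, which is of order $\Lambda^2$. One can then expect the condensate to be at best metastable.
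\item To lowest order all clouds together contain about $\Lambda^{1/2}/N$ photons. This number diverges for $\Lambda\gg N^2$.
\end{itemize}
We show that the first two scales leave no trace in the wave function and that the third is the true limit of Bogoliubov theory. For $N^\kappa\le\Lambda\le N^{2-\kappa}$ the dynamics is described in norm by \eqref{eq:MS} and a renormalized Bogoliubov evolution. For polynomial cutoffs $\Lambda\ge N^{2+\kappa}$ it is not.

Mean-field limits without a cutoff are known for linearly coupled fields. Ammari and Falconi \cite{AF} treated the Nelson model. Leopold, Mitrouskas and Seiringer \cite{LMS} derived the Landau--Pekar equations from the Fr\"ohlich model with a rate, and their paper is our starting point. Norm approximations followed for the regularized Nelson model \cite{FLMP}, the Fr\"ohlich model \cite{L1} and the renormalized Nelson model \cite{FLLM}. In these models one explicit Gross transformation removes the singularity. Nothing similar is available for \eqref{eq:H}, whose effective mass diverges like a power of $\Lambda$ in perturbation theory \cite{HS}. Leopold and Pickl \cite{LP} derived the Maxwell--Schr\"odinger equations for extended charges. Their error bound grows like $\exp(C\Lambda^4)$, so $\Lambda$ may grow at most like a power of $\log N$. The later works \cite{FL,L2,JL} also concern extended charges. We know of no earlier norm approximation in this limit of \eqref{eq:H}, even for fixed $\Lambda$.

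Our proof uses no stability bound for the energy. We construct an approximate solution with an error smaller than any prescribed power of $N$. We work in the representation in which the Pauli--Fierz operator is real, which underlies Hiroshima's positivity theorem \cite{Hi}. There the Gross transformation can be replaced by a Jastrow factor \cite{J} that depends on the field. The ground state representation then cancels the creation and the annihilation of hard pairs at the same time. The logarithm of the factor has to be computed to an order that grows as $\kappa\to0$. We expand it in trees, as is done for the KPZ equation \cite{Ha}, and bound all orders by power counting in the spirit of Weinberg \cite{W}. For the overlap of two clouds we borrow the crossed Cauchy--Schwarz estimate of \cite[Section 6.2]{LMS}. The excitation map is that of \cite{LNSS,LNS}. The renormalization of a Bogoliubov Hamiltonian by a quadratic dressing appears in \cite{FLLM}, and expansions beyond Bogoliubov theory appear in \cite{BPPS,FLMP}.

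Section \ref{sec:results} states the results and Section \ref{sec:prelim} defines the dressing. Section \ref{sec:main} reduces the main theorem to three lemmas. These, and the failure for $\gamma>2$, are proved in Sections \ref{sec:cloud}--\ref{sec:rest}.

\section{Main results}\label{sec:results}

Throughout, $\psi_0\in H^\infty(\R^3)=\bigcap_mH^m(\R^3)$ is normalized, and $(|k|^{-1/2}+|k|^m)\alpha_0\in\hh$ for all $m\ge0$. We rely on the following result.

\begin{proposition}[Theorems 1.1 and 1.2 in \cite{NW}]\label{prop:NW}
For every $m\ge2$ and all data in $H^m\times H^m\times H^{m-1}$ with divergence-free fields, the Maxwell--Schr\"odinger system in the Coulomb gauge has a unique global solution $(\psi,A,\partial_tA)$ that is continuous in this space.
\end{proposition}

For our data the equations then give $\psi,A\in C^\infty(\R;H^\infty)$, $\alpha\in C^1(\R;\hh)$ and $|k|\alpha\in C(\R;\hh)$.

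Let $p_t=|\psi_t\rangle\langle\psi_t|$ and $q_t=1-p_t$. The operator $L_t=h_t-q_th_tq_t$ has finite rank and satisfies $L_t\psi_t=h_t\psi_t$. Hence the unitary $R_t$ defined by $i\partial_tR_t=L_tR_t$, $R_0=1$, maps $\psi_0$ to $\psi_t$. Fluctuations are described in the fixed space
\[
\F(\KK)=\F(\psi_0^\perp)\otimes\F(\hh),\qquad \KK=\psi_0^\perp\oplus\hh .
\]
We write $b,b^*$ for the ladder operators of the particles, $\N_b$ for their number and $\N$ for the total number operator on $\F(\KK)$. If $\Phi^{(n)}$ is the component of $\Phi$ with $\N_b=n$, we set
\[
\iota_N\Phi=\sum_{n=0}^N\frac{b^*(\psi_0)^{N-n}}{\sqrt{(N-n)!}}\Phi^{(n)},\qquad
\iota_{N,t}=W_t\,R_t^{\otimes N}\iota_N,\qquad W_t=W(\sqrt N\alpha_t).
\]
This maps $\{\N_b\le N\}$ unitarily onto $\mathcal H_N$, and $\iota_{N,t}\Omega=\psi_t^{\otimes N}\otimes W_t\Omega$. With $b_t(f)=b(R_t^*q_tf)$ and $n_t(x)=\psi_t(x)b_t^*(x)+\mathrm{h.c.}$, the Bogoliubov Hamiltonian is
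\begin{equation}\label{eq:Bog}
\begin{split}
\mathbb H_\Lambda(t)={}&\dG(R_t^*q_th_tq_tR_t)+H_f+\frac12\iint v(x-y)\,\wick{n_t(x)n_t(y)}\,dx\,dy\\
&+\int\rho_t\,\wick{\hA^2}\,dx-2\int\hA\cdot\big(b_t^*\,D_t\psi_t+\mathrm{h.c.}\big)\,dx .
\end{split}
\end{equation}
Let $\mathbb U_\Lambda(t)$ be its propagator from time $0$ to time $t$.

\begin{proposition}\label{prop:ren}
There are real functions $c_\Lambda$ and a strongly continuous family of unitaries $\mathbb U(t)$ such that $e^{i\int_0^tc_\Lambda}\,\mathbb U_\Lambda(t)\to\mathbb U(t)$ strongly as $\Lambda\to\infty$, locally uniformly in $t$.
\end{proposition}

Our main theorem identifies $\mathbb U(t)$ as the limit of the fluctuation dynamics.

\begin{theorem}\label{thm:main}
Let $0<\kappa\le1$ and $N^\kappa\le\Lambda=\Lambda_N\le N^{2-\kappa}$. There are real functions $\vartheta_N$ such that for all $\Phi\in\F(\KK)$ and $T>0$
\begin{equation}\label{eq:main}
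\lim_{N\to\infty}\ \sup_{|t|\le T}\big\|e^{-itH_N}\iota_{N,0}\Phi-e^{i\vartheta_N(t)}\iota_{N,t}\mathbb U(t)\Phi\big\|=0 .
\end{equation}
\end{theorem}

The proof is in Section \ref{sec:main}. For product states we obtain the mean-field limit and a central limit theorem for the field.

\begin{corollary}\label{cor}
Let $\Lambda$ be as in Theorem \ref{thm:main} and $\Psi_N=\psi_0^{\otimes N}\otimes W(\sqrt N\alpha_0)\Omega$. Let $\gamma_{N,t}$ be the one-particle reduced density matrix of $e^{-itH_N}\Psi_N$. Then $\mathrm{Tr}\,|\gamma_{N,t}-p_t|\to0$ locally uniformly in $t$. For each $g\in\hh$ the distribution of $a(g)+a^*(g)-2\sqrt N\,\mathrm{Re}\scp g{\alpha_t}$ in this state converges to a centered Gaussian.
\end{corollary}

The exponent $2$ cannot be increased.

\begin{theorem}\label{thm:sharp}
Let $\kappa>0$ and $N^{2+\kappa}\le\Lambda=\Lambda_N\le N^{1/\kappa}$, and let $\Psi_N$ be the product state above. Then
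\begin{equation}\label{eq:sharp}
\limsup_{N\to\infty}\ \min_{0\le t\le1/N}\big|\scp{\Psi_N}{e^{-itH_N}\Psi_N}\big|<1 .
\end{equation}
In particular, \eqref{eq:main} is false for $\Phi=\Omega$, for every $T>0$ and every choice of phases.
\end{theorem}

The proof is in Section \ref{sec:sharp}.

\begin{remark}
The lower bound on $\Lambda$ makes the effect of the cutoff on the classical solution smaller than the fluctuation scale $N^{-1/2}$. We use the smoothness of the data in an essential way, and we do not obtain a rate in \eqref{eq:main}.
\end{remark}

\begin{remark}
The window $\Lambda=N^{2+o(1)}$ is left open. Theorem \ref{thm:sharp} also says nothing about reduced density matrices. The computation in \cite{HS} suggests that these follow \eqref{eq:MS} as long as $\Lambda\ll N^4$. We do not prove this.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and basic estimates}

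We fix the interval $I=[-1,T]$, take $N$ large and mostly drop the index $t$. We write $X\lesssim Y$ if $X\le C(\log N)^CY$, so that logarithms are ignored. Set
\[
K=N^{\kappa/8},\qquad \eps=K^{-1/2},\qquad \theta=\lambda\Lambda^{1/4}.
\]
Under the hypothesis of Theorem \ref{thm:main} we have $\theta K\le\eps$ and $\lambda K^2\le\eps$. Photons with $|k|<K$ are called soft and those with $K\le|k|\le\Lambda$ hard, and we split $\hA=\hA_<+\hA_>$ accordingly. Then
\begin{equation}\label{eq:basic}
\norm{\hA^-(x)u}\lesssim\norm{\langle\nabla\rangle\N^{1/2}u},\qquad
\norm{\hA_<(x)u}\lesssim K\norm{(\N+1)^{1/2}u}.
\end{equation}
The first bound also holds for $\hA_<^-$ and $\hA_>^-$. As in \cite[Lemma 10]{FS}, it follows from the Cauchy--Schwarz inequality and $\sup_p\int_{|k|\le\Lambda}|k|^{-1}\langle p+k\rangle^{-2}dk\le C\log\Lambda$.

Let $\mathsf h_0=q_0(-\Delta)q_0\oplus|k|$ on $\KK$. For $\beta\in\{-1,0,1\}$ let $\X^\beta$ be the space in which all norms
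\[
\norm\Phi_{\beta,l}=\norm{(1+\dG(\mathsf h_0))^{\beta/2}(\N+1)^l\Phi}
\]
are finite. An $N$-dependent smooth function $\Phi$ on $I$ is \emph{$O(\eta)$ in $\X^\beta$} if $\sup_I\norm{\partial_t^m\Phi}_{\beta,l}\lesssim\eta$ for all $m,l$. An operator $X$ is \emph{$O(\eta)$ from $\X^\beta$ to $\X^{\beta'}$} if for all $m,l$ there is $l'$ with $\norm{(\partial_t^mX)\Phi}_{\beta',l}\lesssim\eta\norm\Phi_{\beta,l'}$. If no spaces are named, $\beta=\beta'=0$. A form on $\X^1$ is regarded as an operator from $\X^1$ to $\X^{-1}$. When it changes $\N$ by a bounded amount, powers of $\N$ can be moved freely between its two arguments.

We identify $\mathcal H_N$ with $\{\N_b\le N\}$ through $R_t^{\otimes N}\iota_N$ and extend operators by zero. The projection onto $\{\N_b>N\}$ is $O(N^{-1})$. We use the same notation without symmetry in the particles, with $\N_b=\sum_jq_j$. After this identification, the time derivative of a one-particle operator $X$ is that of $R_t^*XR_t$. The operator $R_t-1$ and its time derivatives are smoothing, and the expressions we estimate are multilinear in $R_t,\psi_t,A_t,V_t$ and their adjoints. By the Leibniz rule our bounds therefore hold for all time derivatives, and we display only the undifferentiated ones.

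\subsection{The real representation of the hard photons}

The operators $B(x)=i(\hA_>^+(x)-\hA_>^-(x))$ commute, and the vacuum is cyclic for them in the Fock space of the hard photons. This space is thus the $L^2$-space of a Gaussian measure with expectation $\mathbb E$. The vacuum is the function $1$ and the $r$-photon sector is the $r$th Wiener chaos. A vector $g$ with at most $d$ photons is a polynomial and acts by multiplication. We use Wick's product formula and the standard bounds \cite{Ja}
\begin{equation}\label{eq:hyper}
\norm{gu}\le C_d\norm g\,\norm{(\N+1)^{d/2}u},\qquad \norm g_{L^q}\le q^{d/2}\norm g\quad(q\ge2).
\end{equation}
Annihilation operators act as derivations. The derivation $\delta=\delta_x=-2i\hA_>^-(x)$ is real, because its commutator with $B(y)$ is real. It satisfies $\nabla_x\cdot\delta_x=0$ and $\norm{\delta g}\le C_d\Lambda\norm g$. Put
\begin{gather*}
\partial=\nabla+\lambda\delta,\qquad Z=\nabla-i\lambda\hA_>=\partial-\lambda B,\\
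\xi[g]_k=|k|^{1/2}a_kg,\qquad \Gamma(g,g')=\int\overline{\xi[g]_k}\cdot\xi[g']_k\,dk .
\end{gather*}
Let $\mathsf a(x)$ be a symmetric vector operator that acts trivially on the hard photons. For real polynomials $f$ and $F$ in the hard field, which may depend on the positions,
\begin{align}
\norm{(-i\nabla-\mathsf a-\lambda\hA_>)fu}^2&=\norm{f(-i\nabla-\mathsf a-2\lambda\hA_>^-)u}^2-\scp u{f(Z^2f)u},\label{eq:gs1}\\
\scp{Fu}{H_fFu}&=\int|k|\,\norm{Fa_ku}^2dk+\scp u{F(H_fF)u}.\label{eq:gs2}
\end{align}
Here $Z^2f$ and $H_fF$ are functions. To see \eqref{eq:gs1}, use the rule $(Z-i\mathsf a)(gu)=g(\partial-i\mathsf a)u+(Zg)u$ with $g=f$ and $g=Zf$, and the antisymmetry of $Z-i\mathsf a$. The mixed terms cancel because $f$ and $Zf$ are real. Identity \eqref{eq:gs2} is the usual ground state representation of the Dirichlet form $H_f$.

\subsection{The dressing}

A polynomial $g(x)$ is \emph{stationary} if its $r$-photon component is $g_r(k_1,\dots,k_r)e^{-i(k_1+\dots+k_r)x}$. On this component $\mathcal L=-\Delta+H_f$ is multiplication by $|\sum k_i|^2+\sum|k_i|$. For real stationary $s$, the local energy $\mathcal E[s]=e^{-s}(-Z^2+H_f)e^s$ is the polynomial
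\[
\mathcal E[s]=\mathcal Ls-2\lambda\,\delta\cdot\nabla s-\lambda^2\delta\cdot\delta s-(\nabla s+\lambda\delta s-\lambda B)^2-\Gamma(s,s)+\text{const}.
\]
We want it to be nearly constant. Let $P_{\ge2}$ remove the zeroth and first chaos. Let $m\ge0$ be a mass, which is zero except in Section \ref{sec:sharp}. Starting from $s^{(0)}=s^{(1)}=0$, define real stationary polynomials by
\begin{equation}\label{eq:rec}
\begin{split}
(\mathcal L+m)s^{(n)}&=P_{\ge2}\mathcal Q_n,\\
\mathcal Q_n&=2\delta\cdot\nabla s^{(n-1)}+\delta\cdot\delta s^{(n-2)}+\sum_{i=1}^{n-1}\big(X^{(i)}\cdot X^{(n-i)}+\Gamma(s^{(i)},s^{(n-i)})\big),
\end{split}
\end{equation}
where $X^{(1)}=-B$ and $X^{(i)}=\nabla s^{(i)}+\delta s^{(i-1)}$ for $i\ge2$. At $x=0$ every summand of $\mathcal Q_n$ is rotation invariant. Its one-photon kernel is therefore both parallel and orthogonal to $k$, and so it vanishes. For $s=\sum_{n=2}^M\lambda^ns^{(n)}$ it follows that
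\begin{equation}\label{eq:res}
\mathcal E[s]+ms=E-\sum_{n=M+1}^{2M+2}\lambda^nP_{\ge2}\mathcal Q_n',
\end{equation}
where $E\in\R$ and $\mathcal Q_n'$ consists of some of the summands of $\mathcal Q_n$. With $\exp_M$ the Taylor polynomial of $\exp$ of degree $M$, the dressing factor is
\[
F=\exp_M(S),\qquad S=\sum_{j=1}^Ns(x_j).
\]
The order $M$ will depend only on $\kappa$.

Partition $\R^3$ into cubes $Q$ whose side length is comparable to $\langle k\rangle^{1/2}$ for $k\in Q$. For stationary $g$ we use the seminorms
\[
\tn g_a^2=\sum_{r\ge1}\sum_Q\int\sup_{k_1\in Q}\Big(|k_1|^{3/2-a}|g_r(k_1,\dots,k_r)|^2\Big)dk_2\cdots dk_r .
\]

\begin{lemma}\label{lem:norms}
Let $g,g'$ be stationary polynomials of bounded degree and $\varrho\in L^1\cap L^2$. Then
\begin{gather}
\norm{g-\mathbb Eg}\lesssim\tn g_0\le\Lambda^{1/4}\tn g_{1/2},\qquad
\tn{gg'}_a\lesssim\tn g_a\norm{g'}+\norm g\,\tn{g'}_a,\label{eq:n1}\\
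\Big\|\int\varrho\,(g-\mathbb Eg)\Big\|\lesssim\norm\varrho_2\tn g_{3/2}\le\eps\norm\varrho_2\tn g_{1/2},\qquad
\Big\|\int\varrho\,\xi[g]\Big\|\lesssim\norm\varrho_2\tn g_{1/2},\label{eq:n2}\\
\int\norm{\langle\nabla\rangle^{-1}\xi[g(x)]_ku}^2dk\lesssim\tn g_0^2\,\norm{(\N+1)^Cu}^2 .\label{eq:n3}
\end{gather}
\end{lemma}

\begin{proof}
The first bound holds because $|Q|\le C|k|^{3/2}$. The kernels of $gg'$ are combinations of symmetrized contractions $\int g(y,l)\cdot g'(-l,z)\,dl$. The variable $k_1$ belongs to one of the two factors, and the Cauchy--Schwarz inequality in $l$ gives the product bound. Integration against $\varrho$ multiplies a kernel by $\hat\varrho(\sum k_i)$, and integration over $k_1\in Q$ gives \eqref{eq:n2}.

The operator $\xi[g(x)]_k$ is a finite sum of normal ordered monomials with kernels $|k|^{1/2}g_r(k,y,-z)$, where the photons $y$ are created and the photons $z$ annihilated. By the Cauchy--Schwarz inequality in $z$, the left side of \eqref{eq:n3} is bounded by $C\norm{(\N+1)^Cu}^2$ times a sum of terms
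\[
\sup_p\int\frac{|k|\,|g_r(k,y,z)|^2}{\langle p-k-\sum y_i\rangle^2}\,dk\,dy\,dz .
\]
Finally, $\int_Q\langle p-k\rangle^{-2}dk$ is at most a constant times the side length of $Q$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

The proof rests on three lemmas. The first bounds the cloud to all orders and is proved in Section \ref{sec:cloud}.

\begin{lemma}\label{lem:cloud}
Let $n\ge2$ and $g=(\mathcal L+m)^{-1}P_{\ge2}\mathcal Q$, where $\mathcal Q$ is $\mathcal Q_n$ or one of its summands.
\begin{itemize}
\item[(a)] If $m=0$, then $\tn g_{1/2}^2\lesssim\Lambda^{(n-2)/2}$.
\item[(b)] If $1\le m\le\Lambda^2$ and $0\le a\le3/2$, then $\tn g_a^2\lesssim(\Lambda^2/m)^{n/4}m^{-a/2}$.
\end{itemize}
\end{lemma}

From here until Section \ref{sec:sharp} we assume the hypothesis of Theorem \ref{thm:main}. Section \ref{sec:cloud} uses only that $K\le\Lambda\le N^C$. The dressing changes the Bogoliubov Hamiltonian slightly. Let $\mathbb H_N^\flat(t)$ be \eqref{eq:Bog} with $\wick{\hA^2}$ replaced by
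\[
\mathcal A=\wick{\hA_<^2}+2\hA_<\cdot\hA_>+4\hA_>^+\cdot\hA_>^- .
\]
The second lemma, proved in Section \ref{sec:bog}, trades regularity in time for regularity in energy.

\begin{lemma}\label{lem:bog}
There is a real function $c_N=O(1)$ such that $\mathbb G_N=\mathbb H_N^\flat-c_N$ has the following properties.
\begin{itemize}
\item[(a)] Its propagator $\mathbb U^\flat_N(t,t')$ converges strongly to $\mathbb U(t)\mathbb U(t')^*$, uniformly on $I\times I$.
\item[(b)] Let $g=O(\eta)$ in $\X^{-1}$ vanish near $t=-1$. Then $(i\partial_t-\mathbb G_N)\Phi=g$ has a solution $\Phi=O(\eta)$ in $\X^1$ that vanishes near $t=-1$. If $g$ is smooth with values in $\X^0$, then $\Phi(t)=-i\int_{-1}^t\mathbb U_N^\flat(t,t')g(t')dt'$.
\end{itemize}
\end{lemma}

The third lemma, proved in Section \ref{sec:gen}, says that the dressed equation is a small form perturbation of the Bogoliubov equation.

\begin{lemma}\label{lem:gen}
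Let $M$ be large enough, depending on $\kappa$. There is a real function $E_N(t)$ such that the defect
\[
\mathfrak r[\Phi]=W_t^*\big(i\partial_t-H_N+E_N(t)\big)W_t\,F\,R_t^{\otimes N}\iota_N\Phi(t)
\]
satisfies
\[
F\,\mathfrak r[\Phi]=(i\partial_t-\mathbb G_N)\Phi+Y_1\,i\partial_t\Phi+Y_2\Phi ,
\]
where $Y_1=O(\eps)$ on $\X^0$ and $Y_2=O(\eps)$ from $\X^1$ to $\X^{-1}$. Moreover, $F-1=O(\eps)$. There is a constant $C_0$ such that $(F-1)^j=O(N^{C_0}\eps^j)$ on $\X^{\pm1}$ for every $j$, and $\mathfrak r[\Phi]=O(N^{C_0})$ in $\X^{-1}$ whenever $\Phi=O(1)$ in $\X^1$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We treat $t\ge0$, since negative times are analogous. By density we may assume $\Phi\in\X^0$. Fix $0<t_0<1$ and $\chi\in C_c^\infty((-t_0,0))$ with $\chi\ge0$ and $\int\chi=1$. With Lemma \ref{lem:bog}(b) we solve successively
\[
(i\partial_t-\mathbb G_N)\Phi_0=i\chi\Phi,\qquad
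(i\partial_t-\mathbb G_N)\Phi_{j+1}=-Y_1\,i\partial_t\Phi_j-Y_2\Phi_j .
\]
Then $\Phi_j=O(\eps^j)$ in $\X^1$. Let $\Phi^{[r]}=\sum_{j<r}\Phi_j$ and $\mathfrak r=\mathfrak r[\Phi^{[r]}]$. On $[0,T]$, Lemma \ref{lem:gen} gives $F\mathfrak r=O(\eps^r)$ in $\X^{-1}$. Consequently
\[
\mathfrak r=\sum_{j<r}(1-F)^jF\mathfrak r+(1-F)^r\mathfrak r=O(N^{2C_0}\eps^r)\quad\text{in }\X^{-1}.
\]
Define
\[
\Psi^{\rm app}_t=e^{i\vartheta_N(t)}W_tFR_t^{\otimes N}\iota_N\Phi^{[r]}(t),\qquad \vartheta_N(t)=-\int_0^tE_N ,
\]
and $\Psi_t=e^{-itH_N}\Psi_0^{\rm app}$. The form norms of $H_N$ and $H_N^0$ and the norm $\norm{W_t^*\cdot}_{1,0}$ are comparable up to fixed powers of $N$. Energy conservation thus gives $\norm{W_t^*(\Psi_t-\Psi_t^{\rm app})}_{1,0}\lesssim N^{C_1}$ with $C_1$ independent of $r$. Hence
\[
\frac d{dt}\norm{\Psi_t-\Psi_t^{\rm app}}^2\le2\norm{W_t^*(\Psi_t-\Psi_t^{\rm app})}_{1,0}\norm{\mathfrak r}_{-1,0}\lesssim N^{C_1+2C_0}\eps^r .
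\]
We fix $r$ so large that the right side tends to zero. Since $F-1$ and $\Phi^{[r]}-\Phi_0$ are $O(\eps)$, we obtain
\[
\sup_{0\le t\le T}\big\|e^{-itH_N}\iota_{N,0}\Phi_0(0)-e^{i\vartheta_N(t)}\iota_{N,t}\Phi_0(t)\big\|\to0 .
\]
By Lemma \ref{lem:bog}, $\Phi_0(t)\to\mathbb U(t)\int\chi(t')\mathbb U(t')^*\Phi\,dt'$ uniformly on $[0,T]$. The phase $\vartheta_N$ does not depend on $\Phi$ or $\chi$. Letting $t_0\to0$ proves \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The expectation of $q_1$ in $\iota_{N,t}\Phi$ is at most $\scp\Phi{\min(\N_b/N,1)\Phi}$. This tends to zero uniformly on the compact set $\{\mathbb U(t)\Omega:|t|\le T\}$. By \cite[Lemma 4.2]{LMS}, the trace norm is at most four times the square root of this expectation. The characteristic function of the field observable converges to that of $a(g)+a^*(g)$ in $\mathbb U(t)\Omega$. Up to phases, this vector is the limit of the centered quasi-free states $\mathbb U_\Lambda(t)\Omega$.
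\end{proof}

\section{Bound on the photon cloud}\label{sec:cloud}

Operator bounds do not suffice for Lemma \ref{lem:cloud}, because each $\delta$ in \eqref{eq:rec} has norm of order $\Lambda$. We expand in diagrams instead. The key fact is that a subdiagram diverges at most linearly, and only if it contains at least two photon lines.

\begin{proof}[Proof of Lemma \ref{lem:cloud}]
In case (a) we put $a=1/2$.

\medskip\noindent\textbf{Diagrams.} Iterating \eqref{eq:rec} and Wick's formula writes the kernels of $g$ as finite sums of terms indexed by diagrams. A diagram is a rooted tree with one vertex for each application of $(\mathcal L+m)^{-1}P_{\ge2}$. The children of a vertex are the factors $s^{(i)}$ in the corresponding summand. A child is \emph{marked} if $\nabla$ or $\Gamma$ acts on it. Each $B$ and each $\delta$ in the summand is a \emph{leg} at that vertex, so there are $n$ legs in total. Every leg carries a hard momentum. Some legs are paired; these carry opposite momenta, which are integrated over. A leg in the subtree of a vertex $\nu$ is \emph{open at $\nu$} if it is not paired within this subtree. From \eqref{eq:rec} we read off three rules.
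\begin{itemize}
\item[(D1)] At each vertex, the number of legs plus the number of marked children is two.
\item[(D2)] If $\nu$ is an unmarked child of $\nu'$, then a leg at $\nu'$ is paired with a leg in the subtree of $\nu$.
\item[(D3)] At least two legs are open at each vertex.
\end{itemize}
Let $P_\nu$ be the sum of the momenta open at $\nu$, and $d_\nu^2=|P_\nu|^2+\sum_{\text{open at }\nu}|k|+m$. The kernel of a diagram is bounded by a constant times
\begin{equation}\label{eq:maj}
\int\prod_{\text{legs}}|k|^{-1/2}\prod_\nu\phi_\nu,\qquad
\phi_\nu=\begin{cases}
d_\nu^{-2}&\text{if $\nu$ is the root or unmarked},\\
\min(d_\nu,d_{\nu'})\,d_\nu^{-2}&\text{if $\nu$ is marked and the only child of $\nu'$},\\
d_\nu^{-1}&\text{otherwise}.
\end{cases}
\end{equation}
Indeed, a gradient gives $|P_\nu|\le d_\nu$, and $\Gamma$ gives $|k|^{1/2}\le d_\nu$ for each of its two arguments. The second case corresponds to $B\cdot\nabla s^{(i)}$ and $\delta\cdot\nabla s^{(i)}$. There only the component of $P_\nu$ orthogonal to the momentum $k$ of the leg contributes, and $P_{\nu'}=P_\nu+k$.

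If the momentum $k_1$ of an unpaired leg varies in a cube $Q$, each $d_\nu$ changes by a bounded factor, since $d_\nu^2\ge|k_1|$ whenever $d_\nu$ depends on $k_1$. We may therefore replace the supremum over $Q$ by an average, provided we allow all momenta in $1\le|k|\le2\Lambda$. It remains to bound the integral $\mathcal I$ of $|k_1|^{-a}$ times the square of \eqref{eq:maj}.

This integral belongs to a graph $\mathcal G$ made of two copies of the tree. Its edges are the \emph{tree edges}, one from each non-root vertex $\nu$ to its parent, a \emph{root edge} joining the two roots, and $n$ \emph{photon lines}. The lines join paired legs, and they join each unpaired leg to its copy. Momentum is conserved at every vertex.

\medskip\noindent\textbf{Scales.} Decompose the domain dyadically. For a line $e$ let $r_e/2<|k_e|\le r_e$, and for the other edges let $r_e/2<d_e\le r_e$, where $d_e$ is the corresponding $d_\nu$. The number of regions is a power of $\log\Lambda$, so we may fix one. For $\mu=2,4,8,\dots\le C\Lambda$ let $\mathcal G_\mu$ consist of the edges with $r_e\ge\mu$, and let $z(\mu)$ be its number of independent cycles.

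Choose a spanning tree of $\mathcal G$ greedily, in order of decreasing $r_e$. It contains a spanning forest of each $\mathcal G_\mu$. The momenta of the remaining edges are coordinates with Jacobian one. The volume of the region is thus at most $C\prod_\mu2^{3z(\mu)}$. Using $r=\prod_{\mu\le r}2$ in the integrand as well, we find
\begin{equation}\label{eq:scales}
\mathcal I\lesssim\prod_\mu2^{\deg(\mu)-a\,1(r_*\ge\mu)},\qquad
\deg(\mu)=3z(\mu)-\sum_{e\in\mathcal G_\mu}\omega_e(\mu),
\end{equation}
where $r_*$ is the scale of $k_1$. The weight $\omega_e$ is $1$ for lines and marked tree edges, $2$ for unmarked tree edges and $4$ for the root edge. There is one exception: the edge of a marked only child of $\nu'$ has weight $2$ if the edge above $\nu'$ is not in $\mathcal G_\mu$.

\medskip\noindent\textbf{Degrees.} The degree is a sum over the connected components $\mathcal C$ of $\mathcal G_\mu$. A component with $V$ vertices contributes
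\[
\deg\mathcal C=3-3V+\sum_{e\in\mathcal C}(3-\omega_e).
\]
We distribute the sum among the vertices. A line gives one unit to each end. A tree edge gives one unit to the child and, if its weight is $1$, one unit to the parent. By (D1) a vertex receives at most three units, and a root at most two. If $\mathcal C$ contains the root edge, it follows that $\deg\mathcal C\le0$. If in addition it contains all vertices but misses a line, then $\deg\mathcal C\le-2$.

Now let $\mathcal C$ avoid the root edge. Then $\deg\mathcal C$ is $3$ minus the number of missing units. A unit is missing at each vertex whose upward edge is not in $\mathcal C$, and there is at least one such vertex $\nu$. Suppose no other unit is missing. Then every vertex of $\mathcal C$ is joined to $\nu$ by upward edges in $\mathcal C$. All lines at vertices of $\mathcal C$, and all their marked children, belong to $\mathcal C$. By (D2), so do the unmarked children. Hence $\mathcal C$ consists of the whole subtree of $\nu$ with all its legs paired inside. This contradicts (D3), so $\deg\mathcal C\le1$.

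Suppose $\deg\mathcal C=1$ and $\mathcal C$ has at most one line. Then $\mathcal C$ has exactly one cycle and total weight $2$. By (D1)--(D3), no line has both ends at the same vertex. So $\mathcal C$ consists of a tree edge of weight $1$ from some $\nu$ to $\nu'$ and a parallel line. The vertex $\nu'$ has a marked child and one leg, and this leg is paired with a leg at $\nu$. By (D1) and (D2), $\nu$ is the only child of $\nu'$. The edge above $\nu'$ is not in $\mathcal G_\mu$, so the tree edge has weight $2$, a contradiction. We have shown that
\begin{equation}\label{eq:deg1}
\deg(\mu)\le\tfrac12\,\#\{\text{lines in }\mathcal G_\mu\}.
\end{equation}
If $\mathcal G_\mu$ contains all tree edges and the root edge, then by the first case
\begin{equation}\label{eq:deg2}
\deg(\mu)-a\,1(r_*\ge\mu)\le-a .
\end{equation}

\medskip\noindent\textbf{Conclusion.} In case (b) we use \eqref{eq:deg2} for $\mu\le\sqrt m$ and $\deg(\mu)\le n/2$ otherwise. This gives $\mathcal I\lesssim m^{-a/2}(\Lambda/\sqrt m)^{n/2}$.

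In case (a) let $r$ be the second smallest of the scales of the $n$ lines. By (D3), $d_\nu^2\ge r/2$ for all $\nu$. The exponent in \eqref{eq:scales} is therefore at most $-1/2$ for $\mu\le\sqrt{r/2}$. By \eqref{eq:deg1} it is at most $(n-2)/2$ for $\mu>r$. In between it is at most $(n-1)/2$, because either a line is missing or $r_*\ge\mu$. Thus
\[
\mathcal I\lesssim r^{-1/4}\,r^{(n-1)/4}\,(\Lambda/r)^{(n-2)/2}\le\Lambda^{(n-2)/2}.\qedhere
\]
\end{proof}

\section{Proof of Lemma \ref{lem:gen} (the dressed equation)}\label{sec:gen}

\subsection{Size of the dressing}

Let $f=\exp_M(s)$ and $w=f^2-1$. Lemma \ref{lem:cloud}(a) gives $\tn{\lambda^ns^{(n)}}_{1/2}\lesssim\lambda^2\theta^{n-2}$. Since $\mathbb Es=0$ and $w-2s$ is at least quadratic in $s$, Lemma \ref{lem:norms} implies
\begin{equation}\label{eq:w}
\begin{gathered}
\norm s+\norm w+\tn w_0\lesssim\lambda\theta,\qquad \tn{w-2\lambda^2s^{(2)}}_{1/2}\lesssim\lambda^2\theta,\\
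N\Big\|\int\varrho\, s\Big\|+N\Big\|\int\varrho\, w\Big\|\lesssim\eps\norm\varrho_{L^1\cap L^2}.
\end{gathered}
\end{equation}
Insert $1=p_j+q_j$ on both sides of $s(x_j)$ in $S$. The $pp$ part is $(N-\N_b)\int\rho s=O(\eps)$, and the $qq$ part is $O(\norm s)$. On $\{\N_b=n\}$ the $qp$ and $pq$ parts cost a factor $\sqrt{N(n+1)}$, by the Cauchy--Schwarz inequality. They are thus $O(\sqrt N\norm s)=O(\theta)$. No symmetry is needed here. Hence $S=O(\eps)$ and $F-1=O(\eps)$. The same bound holds for $F_1-1$ and $F_{12}-1$, where
\[
F_1=\exp_M(S-s(x_1)),\qquad F_{12}=\exp_M(S-s(x_1)-s(x_2)).
\]

Up to powers of $N$, the $\X^1$ norms on $\mathcal H_N$ are given by the derivations $\nabla_i$ and $|k|^{1/2}a_k$. In a product they act on one factor at a time, and the derivatives of $S$ are bounded by a fixed power of $N$. This proves $(F-1)^j=O(N^{C_0}\eps^j)$ on $\X^1$ and, by duality, on $\X^{-1}$. The polynomial bound on $\mathfrak r[\Phi]$ follows in the same way, because the function $E_N$ found below is polynomially bounded.

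\subsection{Ground state representation}

Let $\tilde v(x,y)=v(x-y)-V(x)-V(y)+\scp\rho V$ and
\[
\mathcal V=\lambda^2\sum_{i<j}\tilde v(x_i,x_j)-\lambda^2\sum_j\big(V(x_j)-\scp\rho V\big),\qquad \varphi=\int J\cdot\hA_< .
\]
The shift $W_t^*a_kW_t=a_k+\sqrt N\alpha_t(k)$ and \eqref{eq:MS} show that $W_t^*(i\partial_t-H_N)W_t=i\partial_t-\widetilde H$. Up to a real scalar,
\[
\widetilde H=\sum_j\Big((D_j-\lambda\hA(x_j))^2+V(x_j)+\lambda\varphi\Big)+H_f+\mathcal V+O(N^{-\infty}).
\]
The error is a form on $\X^1$. It comes from the Fourier modes of $A_t$ above $\Lambda$ and of $J_t$ above $K$. With $\Xi=R_t^{\otimes N}\iota_N\Phi$ we get $F\mathfrak r[\Phi]=F^2i\partial_t\Phi-\mathfrak m\Phi$, where
\[
\mathfrak m(\Xi',\Xi)=\scp{F\Xi'}{(\widetilde H-E_N)F\Xi}-\sum_j\scp{F\Xi'}{FL_j\Xi}.
\]
So $Y_1=F^2-1=O(\eps)$, and we have to show that $\mathfrak m=\mathbb G_N+O(\eps)$ as a form on $\X^1$. It suffices to show this up to a real scalar of order $O(1)$. Indeed, adding such a scalar to $E_N$ changes $\mathfrak m$ by minus that scalar plus $O(\eps)$.

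We compute with $\exp_M$ as if it were $\exp$. This means that we replace $\exp_M'$ and $\exp_M''$ by $\exp_M$, and $\exp_M(y+z)$ by $\exp_M(y)\exp_M(z)$. Every error term contains at least $M-1$ undifferentiated factors $S$ or $s(x_j)$. The at most two derivatives and the sums over particles cost $N^C$, with $C$ independent of $M$. These errors are therefore $O(N^C\eps^{M-1})$. By Lemma \ref{lem:cloud}(a), the sum in \eqref{eq:res} has norm $\lesssim\Lambda^2\theta^M$, so it contributes an error of the same kind. We fix $M$ so that $N^C\eps^{M-1}\le\eps$.

In the terms of particle $1$ we write $F=f(x_1)F_1$ and apply \eqref{eq:gs1} with $u=F_1\Xi$ and $\mathsf a=A+\lambda\hA_<$. For the field energy we use \eqref{eq:gs2} and
\[
H_fF=F\sum_j\big(H_fs-\Gamma(s,s)\big)(x_j)-F\sum_{i\ne j}\Gamma(s(x_i),s(x_j)).
\]
The first sum combines with $-Z^2f$ to the local energies $\mathcal E[s](x_j)$. By \eqref{eq:res} they can be replaced by a constant, which we put into $E_N$. Define
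\[
\mathcal D=D-\lambda\hA_<-2\lambda\hA_>^-,\qquad
\mathfrak t_g(u',u)=\scp{\mathcal Du'}{g\mathcal Du}+\scp{u'}{g(V-L+\lambda\varphi-\lambda^2c_K)u},
\]
where $c_K=\norm{\hA_<(x)\Omega}^2\le CK^2$. Using $\xi[w]=2f^2\xi[s]$ and the symmetry of $\Xi$ and $\Xi'$, we arrive at
\begin{subequations}
\begin{align}
\mathfrak m(\Xi',\Xi)={}&\int|k|\scp{a_k\Xi'}{F^2a_k\Xi}dk+\scp{F^2\Xi'}{\mathcal V\Xi}\label{eq:a}\\
&+N\mathfrak t_1(F_1\Xi',F_1\Xi)\label{eq:b}\\
&+N\mathfrak t_w(F_1\Xi',F_1\Xi)\label{eq:c}\\
&-\tfrac14N(N-1)\scp{\xi[w(x_1)]F_{12}\Xi'}{\xi[w(x_2)]F_{12}\Xi}+O(\eps).\label{eq:d}
\end{align}
\end{subequations}
The forms $\mathfrak t_1$ and $\mathfrak t_w$ act on the first particle. The terms $(\hA_>^\pm)^2$ have disappeared.

\subsection{Estimates of the four terms}

To keep track of the factors of $N$, let $\mathcal B^\beta=\mathbb C\oplus qH^\beta(\R^3)$ and
\[
\sigma u=\big(\scp\psi u,\sqrt Nqu\big),\qquad \tau(c,u)=c\psi+\lambda u .
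\]
Then $\tau\sigma=1$, and a one-particle operator $X$ satisfies $NX=\sigma^*\hat X\sigma$ with
\[
\hat X=N\tau^*X\tau=\begin{pmatrix}N\scp\psi{X\psi}&\sqrt N\langle\psi|Xq\\ \sqrt NqX\psi&qXq\end{pmatrix}.
\]
By symmetry, the $\X^1$ norms of $\Xi$ control $\sigma_1\Xi$ in $\mathcal B^1$. They also control $\sigma_1\sigma_2\Xi$ in both $\mathcal B^1\otimes\mathcal B^0$ and $\mathcal B^0\otimes\mathcal B^1$. Here and below the other variables and the weights in $\N$ are suppressed.

\medskip\noindent\textbf{Line \eqref{eq:a}.} The first term is $H_f+O(\eps)$, since $F^2-1=O(\eps)$. For the second, note that $p_1\tilde vp_1=p_2\tilde vp_2=0$. By Hardy's inequality $\tilde v$ is bounded from $H^1$ to $L^2$ in either variable. Inserting projections in $\mathcal V$ therefore leaves at most one $p$ per particle, and each $p$ costs $\sqrt N$. It follows that $\mathcal V=\frac12\iint v\,\wick{n_tn_t}+O(\lambda)$, and that $\mathcal V=O(1)$, from $\X^1$ to $\X^0$. So $F^2$ can be dropped here too, with an error $O(\eps)$.

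\medskip\noindent\textbf{Line \eqref{eq:b}.} Expanding $\mathcal D^*\mathcal D$ gives
\[
\mathfrak t_1=qhq+\lambda(\varphi-2\hA\cdot D)+\lambda^2\mathcal A .
\]
We have $2\scp\psi{\hA\cdot D\psi}=\int J\cdot\hA=\varphi+O(N^{-\infty})$. By \eqref{eq:basic}, $\hA\cdot D=O(1)$ and $\mathcal A=O(K^2)$ as forms on $H^1$. Thus, as a form on $\mathcal B^1$,
\[
\hat{\mathfrak t}_1=\begin{pmatrix}\int\rho\,\mathcal A&-2\langle D\psi|\cdot\hA q\\-2q\hA\cdot D\psi&qhq\end{pmatrix}+O(\lambda K^2).
\]
Three of the entries are $O(1)$ by \eqref{eq:basic}. The number conserving part of $\int\rho\,\mathcal A$ is $O(1)$ as well, because $|k|^{-1/2}\rho|k|^{-1/2}$ is bounded. Every pair in $\int\rho\,\mathcal A$ contains a soft photon $k$, and
\[
\int_{|k|<K}\int\frac{|\hat\rho(k+k')|^2}{|k||k'|\langle k\rangle}\,dk'\,dk\lesssim1 .
\]
Hence $\hat{\mathfrak t}_1=O(1)$ if the component $\mathbb C$ of $\mathcal B^1$ is weighted with $(1+\dG(|k|1_{|k|<K}))^{1/2}$. The factor $F_1$ commutes with this weight, with $\nabla_1$ and with $\sigma_1$. We may therefore replace it by $1$ with an error $O(\eps)$.

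What remains is the second quantization of the matrix above. The upper left entry carries the factor $1-\N_b/N$, and the off-diagonal entries carry its square root. These factors are $1+O(N^{-1})$. Lines \eqref{eq:a} and \eqref{eq:b} thus add up to $\mathbb H_N^\flat+O(\eps)$.

\medskip\noindent\textbf{Line \eqref{eq:c}.} By \eqref{eq:basic}, $\mathcal D-D=O(\lambda K)$ from $H^1$ to $L^2$. All entries of $\hat{\mathfrak t}_w$ except the upper left one are therefore $O(\sqrt N\norm w)=O(\theta)$. The upper left entry equals
\[
N\int\big(|D\psi|^2+V\rho-\overline\psi\,h\psi\big)w+O(N\lambda K\norm w),
\]
which is $O(\eps+\theta K)$ by \eqref{eq:w}. So this line is $O(\eps)$.

\medskip\noindent\textbf{Line \eqref{eq:d}.} Let $\xi=\xi[w]$, $U=\sigma_1\sigma_2F_{12}\Xi$ and $U'=\sigma_1\sigma_2F_{12}\Xi'$. Since $\tau_1$ commutes with $\xi(x_2)$ and $\tau_2$ commutes with $\xi(x_1)$,
\[
N^2\scp{\xi(x_1)F_{12}\Xi'}{\xi(x_2)F_{12}\Xi}=\scp{\hat\xi_1U'}{\hat\xi_2U}.
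\]
Put $y=\int\rho\,\xi[s^{(2)}]$. By \eqref{eq:n2}, \eqref{eq:n3} and \eqref{eq:w}, we have $\norm y\lesssim1$ and
\[
\hat\xi=\begin{pmatrix}2y&0\\0&0\end{pmatrix}+O(\theta)\qquad\text{from }\mathcal B^0\text{ to }\hh\otimes\mathcal B^{-1}.
\]
We take $U'\in\mathcal B^0\otimes\mathcal B^1$ and $U\in\mathcal B^1\otimes\mathcal B^0$. Then $\hat\xi_1U'\in\mathcal B^{-1}\otimes\mathcal B^1$ and $\hat\xi_2U\in\mathcal B^1\otimes\mathcal B^{-1}$ lie in dual spaces. The line therefore equals
\[
-\scp{p_1p_2F_{12}\Xi'}{|y|^2\,p_1p_2F_{12}\Xi}+O(\eps),\qquad |y|^2=\int|y_k|^2dk .
\]
Now $y_k$ lies in the first chaos. From $\mathcal Ls^{(2)}=\wick{B^2}$ we see that its kernel satisfies
\[
|y(k,k')|\le\frac{C|\hat\rho(k+k')|}{|k'|^{1/2}(|k|+|k'|)}\le CK^{-3/2}|\hat\rho(k+k')| .
\]
Its operator norm is thus at most $CK^{-3/2}$. The polynomial $|y|^2-\norm y^2$ lies in the second chaos and has kernel $y^*y$, so its norm is $\lesssim K^{-3/2}$. Since $p_1p_2F_{12}=1+O(\eps)$ on symmetric vectors, the line is the scalar $-\norm y^2=O(1)$ plus $O(\eps)$.

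Altogether, $\mathfrak m=\mathbb H_N^\flat-\norm y^2+O(\eps)$. This proves Lemma \ref{lem:gen}.\qed

\section{Remaining proofs}\label{sec:rest}

\subsection{Proof of Proposition \ref{prop:ren} and Lemma \ref{lem:bog}}\label{sec:bog}

Let $\mathbb H$ be $\mathbb H_\Lambda$ or $\mathbb H_N^\flat$. For a symmetric tensor $\mathsf K\in\KK\otimes\KK$, let $\mathcal P^*(\mathsf K)=\frac12\iint\mathsf K\,c^*c^*$, where $c^*$ is the creation operator on $\F(\KK)$. We also view $\mathsf K$ as an antilinear operator. Then
\[
\mathbb H=\dG(\mathsf h)+\mathbb K,\qquad \mathbb K=\mathcal P^*(\mathsf K)+\mathrm{h.c.}
\]
Write $\mathsf h^{(2)}=\mathsf h\otimes1+1\otimes\mathsf h$. The following statements hold locally uniformly in $t$, and also for all time derivatives.
\begin{itemize}
\item[(i)] $(\mathsf h-\mathsf h_0)(1+\mathsf h_0)^{-1/2}$ and $\mathsf K$ are uniformly bounded operators. There are limits $\mathsf h_\infty$ and $\mathsf K_\infty$ with $\norm{\mathsf h-\mathsf h_\infty}_{\rm op}+\norm{\mathsf K-\mathsf K_\infty}_{\rm op}\to0$.
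\item[(ii)] $(1+\mathsf h_0^{(2)})^{-1}\mathsf K$ converges in $\KK\otimes\KK$, and $\norm{(1+\mathsf h_0^{(2)})^{-1/2}\mathsf K}^2\le C\log\Lambda$.
\end{itemize}
Indeed, $R_t^*q_th_tq_tR_t-q_0(-\Delta)q_0$ is of first order, and the Coulomb kernels are Hilbert--Schmidt. Apart from a factor $R_t^*q_t$, the other kernels are bounded by multiples of
\[
|k|^{-1/2}|\widehat{D\psi}(p\pm k)|\qquad\text{and}\qquad(|k||k'|)^{-1/2}|\hat\rho(k\pm k')| .
\]
Statement (i) follows because $|k|^{-1/2}$ is locally square integrable and vanishes at infinity. The two squared norms in (ii) are bounded by $C\int|k|^{-1}\langle k\rangle^{-3}dk$ and $C\int_{|k|\le\Lambda}|k|^{-1}\langle k\rangle^{-2}dk$. The limits are the same for $\mathbb H_\Lambda$ and $\mathbb H_N^\flat$, which differ only at momenta above $K$.

Choose a smooth, sufficiently large function $c(t)$ and define
\[
\mathsf Q=-(\mathsf h^{(2)}+c)^{-1}\mathsf K,\qquad \mathbb B=\mathcal P^*(\mathsf Q)-\mathrm{h.c.},\qquad \mathbb Q=\mathcal P^*(\mathsf Q)+\mathrm{h.c.}
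\]
By (i), the graph norms of $\mathsf h^{(2)}$ and $\mathsf h_0^{(2)}$ are uniformly equivalent. By (ii) and the resolvent identity, $\mathsf Q$ and its time derivatives converge in $\KK\otimes\KK$, and $\norm{(\mathsf h_0^{(2)})^{1/2}\partial_t^m\mathsf Q}^2\le C_m\log\Lambda$. The commutation relations give
\[
[\dG(\mathsf h),\mathbb B]=-\mathbb K-c\,\mathbb Q,\qquad
[\mathbb K,\mathbb B]=\dG(\mathsf K\mathsf Q+\mathsf Q\mathsf K)+\mathrm{Re}\scp{\mathsf K}{\mathsf Q}.
\]
Let $c_\Lambda$, respectively $c_N$, be $\frac12\mathrm{Re}\scp{\mathsf K}{\mathsf Q}$, which is of order at most $\log\Lambda$. Denoting it by $c_*$, we obtain
\begin{gather*}
e^{-\mathbb B}(i\partial_t-\mathbb H+c_*)e^{\mathbb B}=i\partial_t-\dG(\mathsf h)-\mathcal R,\\
\mathcal R=\int_0^1e^{-z\mathbb B}\big(z\,\dG(\mathsf K\mathsf Q+\mathsf Q\mathsf K)-c\,\mathbb Q-i\dot{\mathbb B}\big)e^{z\mathbb B}dz .
\end{gather*}
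The operator $\mathcal R$ is a constant plus a normal ordered quadratic operator with Hilbert--Schmidt coefficients. All coefficients converge, together with their time derivatives. By Gr\"onwall's lemma, the propagator $\mathbb V(t,t')$ of $\dG(\mathsf h)+\mathcal R$ preserves all moments of $\N$ with constants independent of $N$ and $\Lambda$. The generator differs from its limit by $o(1)(\N+1)$. By Duhamel's formula $\mathbb V$ converges strongly to some $\mathbb V_\infty$, and likewise $e^{\mathbb B}\to e^{\mathbb B_\infty}$. Proposition \ref{prop:ren} and Lemma \ref{lem:bog}(a) follow with
\[
\mathbb U(t)=e^{\mathbb B_\infty(t)}\,\mathbb V_\infty(t,0)\,e^{-\mathbb B_\infty(0)} .
\]

We turn to Lemma \ref{lem:bog}(b). The coefficients of the Bogoliubov transformation $e^{z\mathbb B}$ differ from those of the identity by $\mathsf Q$ times a bounded operator. The bound on $\mathsf h_0^{1/2}\mathsf Q$ therefore gives $e^{\pm\mathbb B}=O(1)$ on $\X^1$, with arbitrary real powers of $\N+1$ as weights. By duality the same holds on $\X^{-1}$. So it suffices to solve
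\[
(i\partial_t-\dG(\mathsf h_0)-P)\Phi=g,\qquad P=\dG(\mathsf h-\mathsf h_0)+\mathcal R ,
\]
where $\norm{(\partial_t^jP)\Phi}_{0,l}\le C\norm\Phi_{1,l+1}$. The substitution $\Phi=\Phi'-(1+\dG(\mathsf h_0))^{-1}g$ replaces the source by $(i\partial_t+1-P)(1+\dG(\mathsf h_0))^{-1}g$. We may thus assume that $g=O(1)$ in $\X^0$, having divided by $\eta$.

Duhamel's formula gives $\norm\Phi_{0,l}\lesssim1$. Let $m\ge1$, and assume that $\partial_t^j\Phi$ has been bounded in $\X^0$ for $j<m$ and in $\X^1$ for $j<m-1$. Put
\[
\mathsf x=\sup_I\norm{\partial_t^m\Phi}_{0,l},\qquad \mathsf y=\sup_I\norm{\partial_t^{m-1}\Phi}_{1,l+1}.
\]
Differentiating the equation $m$ times and using Duhamel's formula gives $\mathsf x\lesssim1+\mathsf y$. Differentiating it $m-1$ times and pairing with $(\N+1)^{2l+2}\partial_t^{m-1}\Phi$ gives $\mathsf y^2\lesssim1+\mathsf x+\mathsf y$. Hence $\mathsf x+\mathsf y\lesssim1$, which closes the induction.

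To justify the differentiations, project the equation with $1(\dG(\mathsf h_0)+\N\le n)$. The bounds are uniform in $n$, so a weak limit solves the equation and obeys them. It lies in the domain of $\dG(\mathsf h_0)$ and is therefore given by Duhamel's formula.\qed

\subsection{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

We may assume $\kappa\le1$. For $0\le t\le1/N$ we have $\norm{\psi_t-\psi_0}+\norm{\alpha_t-\alpha_0}\le C/N$, so $|\scp{\iota_{N,t}\Omega}{\iota_{N,0}\Omega}|\to1$. Also $\mathbb U(t)\Omega\to\Omega$. Hence \eqref{eq:sharp} contradicts \eqref{eq:main}.

Suppose that \eqref{eq:sharp} fails, and pass to a subsequence along which the minimum tends to $1$. Put $H'=W_0^*H_NW_0$ and $\Xi_0=\psi_0^{\otimes N}\otimes\Omega$. Average $|\scp{\Xi_0}{e^{-itH'}\Xi_0}|^2$ over $[0,1/N]$. This shows that two independent samples from the spectral measure differ by at most $N$ with probability tending to $1$. There are thus numbers $E_*$ and vectors $\widetilde\Xi$ with
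\begin{equation}\label{eq:quasi}
\norm{\widetilde\Xi-\Xi_0}\to0,\qquad \norm{(H'-E_*)\widetilde\Xi}\le N .
\end{equation}
We contradict this by comparing two dressed states.

\medskip\noindent\textbf{Two Gaussian dressings.} Let $m=\Lambda^2/N^2$, so that $m\ge N^\kappa\Lambda\ge N^2$. Let $s$ and $s'$ be given by \eqref{eq:rec} with masses $m$ and $2m$. By Lemma \ref{lem:cloud}(b),
\[
\tn{\lambda^ns^{(n)}}_0\lesssim N^{-n/4},\qquad \tn{\lambda^ns^{(n)}}_{3/2}\lesssim N^{-(n+3)/4},
\]
and the same holds for $s'$. We fix $M$ so large that the sum in \eqref{eq:res} has norm at most $1/N$. The second order term is explicit, and since $\Lambda\le m\le\Lambda^2$,
\[
N\lambda^4\scp{s^{(2)}}{s'^{(2)}}\asymp\frac1N\iint_{K\le|k|,|k'|\le\Lambda}\frac{dk\,dk'}{|k||k'|(|k+k'|^2+m)^2}\asymp\frac\Lambda{N\sqrt m}=1,
\]
where $\asymp$ means two-sided bounds without logarithms. The squared norms behave in the same way. Along a further subsequence, $N\mathbb Es^2$, $N\mathbb Ess'$ and $N\mathbb Es'^2$ therefore converge to numbers $\Sigma_{11},\Sigma_{12},\Sigma_{22}\in(0,\infty)$.

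Regard $S=\sum_js(x_j)$ and $S'=\sum_js'(x_j)$ as random variables, with the positions drawn from $\rho_0$ independently of each other and of the field. By Lemma \ref{lem:norms}, the quantities
\[
N\int\rho_0\,s,\qquad N\int\rho_0\,(ss'-\mathbb Ess'),\qquad N\int\rho_0\,s^4,
\]
and their analogues have norm $\lesssim N^{-1/4}$. By \eqref{eq:hyper} this persists in $L^q$ for $q\le(\log N)^2$. Given the field, $(S,S')$ is a sum of independent terms. The central limit theorem shows that it converges in law to a centered Gaussian vector with covariance $\Sigma$.

For independent centered variables, Rosenthal's inequality in the form of \cite{P} reads
\[
\Big\|\sum Y_j\Big\|_q\le C\sqrt q\Big(\sum\norm{Y_j}_2^2\Big)^{1/2}+Cq\Big(\sum\norm{Y_j}_q^q\Big)^{1/q}.
\]
Applied conditionally, it gives $\norm S_q\le C\sqrt q$ for $4\le q\le(\log N)^2$. In this section we take $F=\exp_{\lfloor\log N\rfloor}(S)$, and similarly $F'$. Then $F$ is bounded in every $L^q$. The last two terms of its Taylor sum are smaller than every power of $N$ in every $L^q$, so we may differentiate $F$ like $e^S$. These bounds also hold uniformly if one or two positions are frozen. Moreover, the expectations of $F$, $SF$, $FF'$ and $SFF'$ converge to the corresponding Gaussian expectations.

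\medskip\noindent\textbf{The action of $H'$.} We claim that for some $E_m\in\R$
\begin{equation}\label{eq:act}
\norm{(H'-E_m+mS)F\Xi_0}=o(m),
\end{equation}
and likewise for $F'$ with $2m$ and $E_{2m}$. Let $\Pi_j=-i\nabla_j-A_0^\Lambda(x_j)-\lambda\hA_<(x_j)$, where $A_0^\Lambda$ is the classical field cut off at $\Lambda$. The kinetic term of particle $j$ maps $F\Xi_0$ to
\[
-(Z_j^2F)\Xi_0-2i(Z_jF)\cdot\Pi_j\Xi_0+F\Pi_j^2\Xi_0 .
\]
Here $Z_jF=F(X_j+\lambda\zeta_j)$, with $X_j=(\partial s-\lambda B)(x_j)$ and $\zeta_j=\delta_{x_j}(S-s(x_j))$. The terms containing a single cloud add up to $F\sum_j\mathcal E[s](x_j)\Xi_0$. By \eqref{eq:res} this is $F(NE-mS)\Xi_0$ up to a bounded error. Apart from a scalar, the rest of $H'F\Xi_0$ is $F$ times the sum of the following three vectors, up to errors smaller than every power of $N$:
\begin{subequations}
\begin{align}
&\Big(\sum_j\Gamma(s,s)(x_j)-\Gamma(S,S)-\sum_j\big(\lambda^2\delta_{x_j}\cdot\zeta_j+2\lambda\zeta_j\cdot X_j+\lambda^2\zeta_j^2\big)\Big)\Xi_0,\label{eq:s1}\\
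&-2i\sum_j(X_j+\lambda\zeta_j)\cdot\Pi_j\Xi_0,\label{eq:s2}\\
&\Big(\sum_j\Pi_j^2+\lambda^2\sum_{i<j}v(x_i-x_j)+\sqrt Na^*(1_{|k|<K}|k|\alpha_0)\Big)\Xi_0 .\label{eq:s3}
\end{align}
\end{subequations}
In every $L^q$ we have $X_j\lesssim\lambda\Lambda$ and $\zeta_j\lesssim\Lambda$, and the two terms with $\Gamma$ are $\lesssim\Lambda$. Fix $\eta>0$. By the inequalities of Markov and H\"older, we may bound the multiplication operators $F$, $X_j$ and $\zeta_j$ by $N^\eta$, $N^\eta\lambda\Lambda$ and $N^\eta\Lambda$. The resulting errors are smaller than every power of $N$.

Since $S-s(x_j)$ commutes with $\nabla_j$, \eqref{eq:basic} gives the better $L^2$ bound $\norm{\zeta_j\Xi_0}+\norm{\zeta_j\cdot\Pi_j\Xi_0}\lesssim1$. It implies $\norm{(\delta_{x_j}\cdot\zeta_j)\Xi_0}\lesssim\Lambda$. So \eqref{eq:s1} has norm $\lesssim N^\eta\Lambda$.

In \eqref{eq:s2}, the terms containing $\zeta_j$ or $\hA_<$ have norm $\lesssim K\Lambda$. In the other terms we insert $p_j+q_j$. The $q_j$ parts are $\lesssim\sqrt N\lambda\Lambda=\Lambda$ by orthogonality. The $p_j$ parts give $N\norm{\int\varrho\cdot(\nabla s+\lambda\delta s-\lambda B)}$ with a smooth $\varrho$, and this is $\lesssim\Lambda$. Finally, \eqref{eq:s3} has norm $\lesssim N$. The total is $\lesssim N^{2\eta}K\Lambda$, which is $o(m)$ for small $\eta$. This proves \eqref{eq:act}.

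\medskip\noindent\textbf{Conclusion.} Pair \eqref{eq:act} with $\widetilde\Xi$ and use \eqref{eq:quasi}. Since $\mathbb E(SF)/\mathbb EF\to\Sigma_{11}$, and similarly for $F'$, we get
\[
E_m=E_*+m\Sigma_{11}+o(m),\qquad E_{2m}=E_*+2m\Sigma_{22}+o(m).
\]
Next evaluate $\scp{F'\Xi_0}{H'F\Xi_0}/\scp{F'\Xi_0}{F\Xi_0}$ by letting $H'$ act to the right and to the left. This gives
\[
E_m-m(\Sigma_{11}+\Sigma_{12})=E_{2m}-2m(\Sigma_{22}+\Sigma_{12})+o(m).
\]
The three relations force $\Sigma_{12}=0$, whereas $\Sigma_{12}>0$.\qed

\end{document}
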